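\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\G{\mathbb G}
\def\n{\mathbf n}
\def\p{\mathbf p}
\def\tp{\tilde{\mathbf p}}
\def\tq{\tilde q}
\def\tQ{\tilde Q}
\def\qbinom#1#2{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Divisibility of $q$-hypergeometric sums]{Divisibility of terminating\\[5pt] $q$-hypergeometric sums is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For $k\in\Z$, the $q$-shifted factorial is determined by
$$
(x;q)_0=1,\qquad (x;q)_{k+1}=(1-xq^k)(x;q)_k .
$$
We write $[n]=(1-q^n)/(1-q)$, $\qbinom nk$ for the $q$-binomial coefficient, and $\Phi_n(q)$ for the $n$-th cyclotomic polynomial.
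A $q$-congruence asserts that a sum built from these symbols is divisible by a product of cyclotomic polynomials.
Many of them refine congruences modulo prime powers. Rodriguez-Villegas \cite{RV} conjectured, and Mortenson \cite{Mo} proved, four congruences modulo $p^2$ for truncated ${}_2F_1$ series. Guo and Zeng \cite{GZe} proposed $q$-analogues, and Guo, Pan and Zhang \cite{GPZ} established all of them by showing that
\begin{equation}\label{gpz}
\sum_{k=0}^{n-1}\frac{(q^r;q^d)_k(q^{d-r};q^d)_k}{(q^d;q^d)_k^2}
\equiv(-1)^aq^{(ad+r)(a-\frac{n-1}2)-d\binom{a+1}2}\pmod{\Phi_n(q)^2},
\end{equation}
where $\gcd(n,d)=1$, $0\le a<n$ and $n\mid ad+r$. Other moduli involve many cyclotomic polynomials at once. For odd $n$, Guo \cite{Gu} obtained
\begin{equation}\label{guo}
\sum_{k=0}^{(n-1)/2}(-1)^kq^{k^2}[4k+1]\frac{(q;q^2)_k^3}{(q^2;q^2)_k^3}
\equiv[n](-q)^{\frac{(n-1)^2}4}\pmod{[n]\Phi_n(q)^2}.
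\end{equation}
The multiplicities may also be unbounded. Bressoud's finite Rogers--Ramanujan identity \cite{Br} implies
\begin{equation}\label{bre}
\sum_{k=-n}^n(-1)^kq^{\frac{k(5k-1)}2}\qbinom{2n}{n+k}\equiv0\pmod{(q^{n+1};q)_n},
\end{equation}
and this modulus contains $(1-q)^n$.

Such statements are proved one family at a time, usually by finding a suitable transformation formula or WZ pair. This remains true of the creative microscoping method of Guo and Zudilin \cite{GZu}; see \cite{LT} for two conjectures settled in 2026. For \emph{identities} between terminating sums there is a general proof theory, due to Wilf and Zeilberger \cite{WZ}. It does not decide congruences, because the leading coefficient of a recurrence may vanish at roots of unity for every $n$. Automatic methods exist for special classes of congruences modulo primes and their powers \cite{CHZ,FH}. For a single $q$-hypergeometric term, Adamczewski, Bell, Delaygue and Jouhet \cite{ABDJ} gave integrality criteria extending those of Landau and Christol. We know of no published decision procedure for sums.

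In this paper we give one, for any number of summations and parameters and for any $q$-hypergeometric modulus. By a \emph{term} we mean an expression
\begin{equation}\label{term}
(-1)^{A}q^{B}\prod_j(q^{a_j};q^{d_j})_{L_j}^{\epsilon_j}.
\end{equation}
Here $a_j,d_j$ are positive integers and $\epsilon_j=\pm1$, while $A,B$ are integer-valued polynomials of degree at most $2$, and the $L_j$ affine functions with integer coefficients, in parameters $\n=(n_1,n_2,\dots)$ and summation variables $k_1,\dots,k_l$. The parameters range over the nonnegative integers, and $|\n|$ is their sum. A \emph{multisum} $F_\n(q)$ is a finite $\Z$-linear combination of sums of terms. Each sum is taken over the integer points $(\n,k_1,\dots,k_l)$ of a rational polyhedron that has bounded fibres over $\n$ and on which all $L_j\ge0$.

Multisums are closed under addition, multiplication and $q\mapsto1/q$. They allow factors such as $(1\pm q^L)^{\pm1}$ with $L\ge1$, and $(-q^a;q^d)_L^{\pm1}$. With extra summation variables they also allow polynomial factors, floor functions and restrictions to residue classes.

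For $D\ge1$, let $R_D$ be the ring of those elements of $\Q(q)$ that have no pole at any root of unity of order prime to $D$. A value of a multisum lies in $R_1$ exactly when it lies in $\Z[q,q^{-1}]$.

\begin{theorem}\label{main}
Given a multisum $F_\n(q)$ and an integer $D\ge1$, one can compute an integer $n^*$ with the following property. If $F_\n(q)\in R_D$ whenever $|\n|\le n^*$, then $F_\n(q)\in R_D$ for all $\n$.
\end{theorem}

\begin{corollary}\label{cor}
There is an algorithm which, given a multisum $F_\n(q)$, a term $H_\n(q)$ and $D\ge1$, decides whether
$$
F_\n(q)\equiv0\pmod{H_\n(q)}
$$
holds in $R_D$ for all $\n$. For a single parameter $n\ge1$, the modulus may also be $H_n(q)\Phi_n(q)^r$ with any given $r\ge0$.
\end{corollary}

For example, \eqref{bre} is a statement of this kind with $D=1$. So are \eqref{guo}, with $D=2$, and \eqref{gpz} for fixed $0<r<d$, with $D=d$. The bound $n^*$ is computable, but we do not claim that it is practical. Sums with a varying base such as $q^n$ are not covered.

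The main step is a local-global principle, which says that the large cyclotomic factors control all the others.

\begin{theorem}\label{locglob}
Given a multisum $F_n(q)$ with one parameter and an integer $D\ge1$, one can compute an integer $A$ with the following property. If $F_n(q)$ has no pole at the primitive $m$-th roots of unity whenever $\gcd(m,D)=1$ and $n\le Am$, then $F_n(q)\in R_D$ for all $n$.
\end{theorem}

Both theorems rest on a reciprocity formula, Lemma \ref{rec}, which is built from Faddeev's quantum dilogarithm \cite{Fa}. Its closest predecessors come from quantum topology. Garoufalidis and Kashaev \cite{GK} evaluated one-dimensional state integrals at rational points. Bettin and Drappeau \cite{BD} found an exact modular relation for $(q;q)_k$ at roots of unity. Garoufalidis and Wheeler \cite{GW} proved modularity of the generalized $q$-hypergeometric equation, and expect it for all proper $q$-hypergeometric modules.

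The formula shows that pole orders grow linearly in $n$, uniformly in the root of unity. Taking a norm then excludes all growth and proves Theorem \ref{locglob}. This step exploits the $p$-adic proximity of roots of unity, as Habiro \cite{Ha} does. Theorem \ref{main} follows by a Diophantine extrapolation. Implied constants and constants called $C$ are computable from the input, unless a subscript indicates further dependence.

\section{Proof of Theorem \ref{locglob}}

Write $e(x)=e^{2\pi ix}$. Let $M$ be an even multiple of all the $d_j$ occurring in $F_n$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$ with $c\ge1$, put
$$
\omega=c\tau+d,\qquad q=e(\tau/M),\qquad\tq=e(-\gamma\tau/M),\qquad Q=q^M,\qquad\tQ=\tq^M .
$$
On the group $\G=\C\times\Z/c\Z$, whose elements we write as $w=(Y,\ell)$, define
$$
\langle w,w'\rangle=e\Big(\frac{YY'}{c\omega}-\frac{a\ell\ell'}c\Big),\qquad
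\p=(\omega,-d),\qquad\tp=(1,-1),\qquad\tilde w=\langle w,\tp\rangle .
$$
Then $\langle\p,\p\rangle=Q$, $\langle\p,\tp\rangle=1$ and $\langle\tp,\tp\rangle=\tQ$. The kernel of $w\mapsto\tilde w$ is $\Z\p$.

A \emph{dual sequence} is a sequence of row vectors $G_g(x)$, $g\ge g_0$, over $\Q(e(1/M))(x)$ such that
$$
G_{g+1}(x)=G_g(x)B(x,x^g).
$$
Here $B(x,X)$ is a matrix of rational functions over $\Q(e(1/M))$ whose denominator does not vanish identically at $X=x^g$ for $g\ge g_0$.

\begin{lemma}\label{rec}
One can compute finitely many dual sequences with the following property. Let $0\le n_0<2M$, let $\gamma$ be as above, and let $\tau_0\in\R$ satisfy $0<c\tau_0+d<2$. Then for one of these sequences we have
\begin{equation}\label{recip}
F_{n_0+2MN}(q)=G_g(\tq)\,W(N\p-g\tp,\tau)\qquad(N\ge1,\ g\ge g_0)
\end{equation}
wherever the right-hand side is defined. Here $W(s,\tau)$ is a column vector, independent of $N$ and $g$, which is holomorphic in a neighbourhood of $([-3,3]\times\Z/c\Z)\times\{\tau_0\}$. For $\gamma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\tau_0=\sqrt2$, this neighbourhood and a bound for $W$ are computable.
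\end{lemma}

\begin{proof}
\emph{Step 1: a normal form.} If some $L_j$ is constant, replace it by a new summation variable constrained to equal it. Split $n$ and the summation variables into residue classes modulo $2M$. On each class the sign is constant, and $q^B$ is a fixed power of $q$ times $Q$ raised to a polynomial with integer coefficients. Each $(q^{a_j};q^{d_j})_{L_j}$ splits into $M/d_j$ factors with base $Q$.

Suppose that $p$ of the factors now have $\epsilon_j=1$. For each defining inequality $L\ge0$ of the polyhedron, insert $p+1$ copies of
\begin{equation}\label{one}
\sum_{k=0}^L\frac{(-1)^kQ^{k(k+1)/2}}{(Q;Q)_k(Q;Q)_{L-k}}=1,
\end{equation}
which is a case of the $q$-binomial theorem, and split the new variables by parity. Then $F_{n_0+2MN}$ is a $\Z[q,q^{-1}]$-linear combination of sums
\begin{equation}\label{normal}
\sum_{k=(N,k_1,\dots,k_l)\in P}Q^{B(k)}\prod_j(q^{a_j};Q)_{L_j(k)}^{\epsilon_j},\qquad
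B(k)=\sum_{i\le i'}B_{ii'}k_ik_{i'}+\sum_iB_ik_i .
\end{equation}
Here $k_0=N$, all coefficients are integers, and $L_j=L_j^0+\lambda_j$ has linear part $L_j^0\ne0$. It suffices to treat one such sum, since formulas of the shape \eqref{recip} are added by concatenating vectors.

Let $q$ not be a root of unity, and replace each $q^{a_j}$ by $q^{a_j}e^{c_j\delta}$ with $c_j\neq0$. Then \emph{at every integer point outside $P$ the summand tends to $0$ as $\delta\to0$}. Indeed, if one of the original inequalities fails, then its copies of \eqref{one} supply at least $p+1$ zeros, against at most $p$ simple poles. Otherwise there is at least one zero and no pole.

\emph{Step 2: interpolating the summand.} Recall that Faddeev's function
$$
\varphi(Y)=\frac{\big(e((Y-1)/\omega);e(-1/\omega)\big)_\infty}{\big(e(Y);e(\omega)\big)_\infty}\qquad(\operatorname{Im}\omega>0)
$$
continues meromorphically to $\omega\in\C\setminus(-\infty,0]$; see \cite{Fa} and \cite[Appendix A]{AK}. It satisfies
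$$
\varphi(Y+\omega)=(1-e(Y))\varphi(Y),\qquad\varphi(Y+1)=(1-e(Y/\omega))\varphi(Y).
$$
Its poles lie in $-\Z_{\ge0}\omega-\Z_{\ge0}$ and its zeros in $\Z_{>0}\omega+\Z_{>0}$. Let $Y=X+iy\sqrt\omega$ with $y$ real and $X,\omega$ in compact sets. Then $|\varphi(Y)|\asymp1$ as $y\to+\infty$, and $|\varphi(Y)|\asymp|e((Y-\frac{1+\omega}2)^2/2\omega)|$ as $y\to-\infty$. The standard integral for $\log\varphi$ and the inversion formula make these bounds effective.

We use the version of level $c$ (compare \cite{AK2,Di}),
$$
S(Y,\ell)=\prod_{\substack{0\le j,j'<c\\ jd+j'\equiv\ell\ (\mathrm{mod}\ c)}}\varphi\Big(\frac{Y+j\omega+j'}c\Big).
$$
Shifting the indices gives
$$
S(w+\p)=(1-\langle w,\p\rangle)S(w),\qquad S(w+\tp)=(1-\tilde w)S(w).
$$
The first coordinates of its poles and zeros lie in the same two sets as before. Moreover $|S|\asymp_\gamma1$ as $y\to+\infty$, and $|S|\asymp_\gamma|e((Y-\frac{1+\omega}2)^2/2c\omega)|$ as $y\to-\infty$.

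We shall choose large integers $J,R,T$, in this order and independently of $\gamma$ and $\tau_0$. Let $0\le b_j<M$ with $b_j\equiv-a_jd\pmod M$, and set
$$
\alpha_j=\Big(\frac{a_j\omega+b_j}M,\,-\frac{a_jd+b_j}M\Big)+\epsilon_jR\tp .
$$
Then $\langle\alpha_j,\p\rangle=q^{a_j}$, and $\tilde\alpha_j$ is $\tq^{\,b_j+\epsilon_jMR}$ times an $M$-th root of unity. As $\gamma$ varies, there are only finitely many possibilities for the monomials $\tilde\alpha_j$. We call a rational function \emph{universal} if it can be computed from \eqref{normal} and these monomials alone.

For $w=(w_0,\dots,w_l)\in\G^{l+1}$ put
$$
f(w)=\prod_{i\le i'}\langle w_i,w_{i'}\rangle^{B_{ii'}}\prod_i\langle w_i,\p\rangle^{B_i}\prod_jS\big(\alpha_j+\lambda_j\p+L_j^0(w)\big)^{\epsilon_j}.
$$
Shifting any $w_i$ by $\tp$ multiplies $f$ by a universal rational function of $\tq,\tilde w_0,\dots,\tilde w_l$. From now on $\tau$ lies in a small disc about $\tau_0$. Consider the region $Y_i=X_i+iy_i\sqrt\omega$ with $|X_i|\le10J$ and $y_i\in\R$. For $R$ large, $f$ is holomorphic there, as one sees from the sign of $\operatorname{Re}(Y/\sqrt\omega)$ at the argument of each $S$. Since $|\omega|<2$, the asymptotics give $|f|\ll_{\gamma,\tau_0}\exp(C\sum_i|y_i|/(c|\omega|^{1/2}))$ in this region. Hence for $T$ large
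\begin{equation}\label{growth}
|f(w)|\ll_{\gamma,\tau_0}\prod_i\max(|\tilde w_i|,|\tilde w_i|^{-1})^{T-1}.
\end{equation}

\emph{Step 3: an indefinite sum of $f$.} Let
$$
\psi(x)=\frac{x^T}{\prod_{j=1}^{2T}(1+x\tQ^j)},\qquad\text{so that}\qquad
\frac{\psi(x\tQ)}{\psi(x)}=\tQ^T\frac{1+x\tQ}{1+x\tQ^{2T+1}} .
$$
Let $\Gamma=(\eta+i\sqrt\omega\,\R)\times\Z/c\Z$, oriented upwards. We choose $\eta\in(0,1)$ and shrink the disc so that the contours $\Gamma+k\tp$, $0\le k\le J$, avoid the poles of $\psi(\tilde w)$. For $\beta\ge0$, $1\le j\le2T$ and $1\le k\le J$, define two operations on a function $\phi$ of one variable $w=(Y,\ell)$:
$$
(I_\beta\phi)(z)=\frac1{2\pi i\,\psi(\tilde z)}\int Y^\beta\phi(w)\psi(\tilde w)\frac{d\tilde w}{\tilde w-\tilde z},\qquad
E_{\beta,j,k}\,\phi=\sum_wY^\beta\phi(w).
$$
The sum is over the finitely many $w$ between $\Gamma+(k-1)\tp$ and $\Gamma+k\tp$ with $\tilde w=-\tQ^{-j}$. The integral is over $\Gamma$, indented so that a pole $z+k'\p$ lies on its left exactly when $k'<0$, while the poles of $\psi$ stay on their sides. Thus it is the expression with contour $\Gamma$, plus finitely many values $\pm Y^\beta\phi$ at points $z+k'\p$. It is therefore holomorphic in $(z,\tau)$, and
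\begin{equation}\label{plemelj}
(I_0\phi)(z+\p)-(I_0\phi)(z)=\phi(z).
\end{equation}

Apply one of these operations to $f(z_0,w_1,\dots,w_l)$ in each variable $w_i$, with exponent $\beta_i$ and new variable $z_i$. By \eqref{growth} the result $\Sigma(z)$ is holomorphic in the box where $|\operatorname{Re}Y(z_i)|<2J$ and $|\operatorname{Im}Y(z_i)|<1$ for $0\le i\le l$. Let $I$ be the set of integrated variables. We order these functions first by $\#I$ and then by $(\beta_i)_{i\in I}$ in graded lexicographic order.

We claim that for each $0\le i\le l$
\begin{equation}\label{dualrec}
\sum_{j=0}^Jc_j(\tq,\tilde z)\Sigma(z+j\tp_i)=\sum_{\Sigma'}\sum_{j=0}^Jc_{\Sigma',j}(\tq,\tilde z)\Sigma'(z+j\tp_i).
\end{equation}
Here $\tp_i$ denotes $\tp$ in the $i$-th coordinate, the coefficients are universal, the $c_j$ are not all zero, and $\Sigma'$ runs over finitely many earlier functions.

To see this we use the counting argument of Sister Celine and of \cite{WZ}. Let
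$$
H(w,z)=f(z_0,w)\prod_{i'\in I}\frac{\psi(\tilde w_{i'})\,\tilde w_{i'}}{\psi(\tilde z_{i'})(\tilde w_{i'}-\tilde z_{i'})},
$$
where for $i'\notin I$ the value of $\tilde w_{i'}$ is the one prescribed by its operation. Consider the $(J+1)^{\#I+1}$ quotients
$$
H(w+\mathbf k\tp,z+j\tp_i)/H(w,z),\qquad0\le j\le J,\quad\mathbf k\in\{0,\dots,J\}^I .
$$
Over a common denominator, their numerators have degree at most $CJ$ in the $\#I$ variables $\tilde w_{i'}$, with $C$ independent of $R$ and $T$. For $J$ large we obtain a nontrivial universal relation
$$
\sum_{j,\mathbf k}c_{j,\mathbf k}(\tq,\tilde z)H(w+\mathbf k\tp,z+j\tp_i)=0 .
$$
Following Wegschaider \cite{We}, take the least multi-index $\nu$ such that $\sum_{\mathbf k}c_{j,\mathbf k}\mathbf k^\nu\ne0$ for some $j$. Multiply the relation by $Y^{\beta+\nu}$, integrate with the measure $\prod_{i'\in I}d\tilde w_{i'}/\tilde w_{i'}$, and sum over the other variables.

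For irrational $\omega$ and generic $z$, all the terms admit a common contour. Namely, a pole $z_{i'}+k''\tp+k'\p$ is put on the left exactly when $k'<0$. This rule is invariant under shifts by $\tp$. So after the substitution $w\mapsto w-\mathbf k\tp$ we can move the contour back, crossing only simple poles of $\psi$. Their residues give functions with fewer integrations. The remaining integrals carry the factor $\sum_{\mathbf k}c_{j,\mathbf k}(Y-\mathbf k)^{\beta+\nu}$, which equals
$$
\pm\binom{\beta+\nu}{\nu}\Big(\sum_{\mathbf k}c_{j,\mathbf k}\mathbf k^\nu\Big)Y^\beta
$$
plus earlier monomials. This proves \eqref{dualrec}, which extends to all $(z,\tau)$ by analytic continuation.

By induction on the order, \eqref{dualrec} continues each $\Sigma$ meromorphically to all real parts. We do this one coordinate at a time, and the other equations persist by the identity theorem.

Now let $\Sigma$ be the function obtained by applying $I_0$ in every variable. Only finitely many earlier functions arise from it by repeated use of \eqref{dualrec}. Let $\boldsymbol\Sigma$ be the column of the translates of all these functions by $\{0,\dots,J\}^{l+1}\tp$, with first entry $\Sigma$. It is holomorphic for $|\operatorname{Re}Y(z_i)|\le1$, and
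\begin{equation}\label{system}
\boldsymbol\Sigma(z)=\mathcal A_i^\pm(\tq,\tilde z)\,\boldsymbol\Sigma(z\pm\tp_i)
\end{equation}
with universal matrices $\mathcal A_i^\pm$. Let $\Delta(\tq,\tilde z)$ be their common denominator. By \eqref{plemelj}, the mixed difference of $\Sigma$ with step $\p$ in $z_1,\dots,z_l$ equals $f$. This holds first in the box and then, by continuation, for all real parts.

\emph{Step 4: conclusion.} Take a large integer $\kappa$. Let $v$ run over the vectors $(1,\pm\kappa,\dots,\pm\kappa^l)$, and let $v_0$ be the one with all signs positive. We require that $P$ lie in the box $-\kappa^iN\le k_i<\kappa^iN$ for $N\ge1$, that all $L_j^0(v_0)\ne0$, and that $\kappa>2\deg\Delta$. The last condition ensures that no substitution $\tilde z=\tQ^{\mathbf k}X^v$ turns $\Delta$ into the zero polynomial in $\tq,X$.

Identify $\delta\in\C$ with $(\delta,0)\in\G$ and put $\Pi=\prod_jS(\alpha_j+L_j^0(v_0)\delta)^{\epsilon_j}$. Then
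$$
\frac{f(k\p+v_0\delta)}\Pi=\big(Q^{B(k)}+O_{k,\gamma,\tau}(\delta)\big)\prod_j\big(q^{a_j}e(L_j^0(v_0)\delta/c);Q\big)_{L_j(k)}^{\epsilon_j}.
$$
By Step 1, for real irrational $\tau$ the sum \eqref{normal} is the limit as $\delta\to0$ of these expressions summed over the box. For generic $z$ we have
$$
\sum_{k\in\text{box}}f(k\p+z)=\sum_v\pm\Sigma(vN\p+z).
$$
Put $s=N\p-g\tp$. By \eqref{system} we pass from $\boldsymbol\Sigma(vN\p+z)$ to $\boldsymbol\Sigma(vs+z)$ in $g$ steps of size $-v\tp$. Since $\langle\p,\tp\rangle=1$, the matrices are evaluated at $\tQ^{-iv}\tilde z$ for $0\le i<g$, so they do not depend on $N$. For $Y(s)$ near $[-3,3]$ and small $z$, the vector $\boldsymbol\Sigma(vs+z)$ becomes holomorphic on multiplication by a fixed product of translates of $\Delta$. By the choice of $\kappa$ we may now set $z=v_0\delta$. Finally, on shifting each $\alpha_j$ by $-2\epsilon_jR\tp$ we see that $1/\Pi$ is a holomorphic function times a universal rational function of $\tq,\tilde\delta$.

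Thus \eqref{normal} is the constant term at $\tilde\delta=1$ of a product $H_g(\tq,\tilde\delta)U(s,\delta,\tau)$. Here $U$ is a holomorphic column, and $H_g$ is a universal row satisfying
$$
H_{g+1}=H_g\,\mathcal B(\tq,\tq^{\,g},\tilde\delta),
$$
where the denominator of $\mathcal B$ is not divisible by $\tilde\delta-1$. For $g\ge g_0$, say, the matrix $\mathcal B(\tq,\tq^{\,g},\tilde\delta)$ is regular at $\tilde\delta=1$. Hence the Laurent coefficients of $H_g$ of order at most $0$ in $\tilde\delta-1$ form a dual sequence $G_g$. Taking for $W$ the matching Taylor coefficients of $U$ gives \eqref{recip}, first for real irrational $\tau$ and then by continuation. The last assertion of the lemma holds because $W$ comes from explicit integrals with the effective bound \eqref{growth}.
\end{proof}

The next lemma describes poles at $x=1$, uniformly in a holomorphic coefficient.

\begin{lemma}\label{local}
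Given a dual sequence $G_g$, one can compute $g_1,g_2,C$ and a finite set of nonnegative rationals with the following property. Let $V(t,u)$ be any column vector over $\C[[t,u]]$, and let $k(g)\ge0$ be the pole order at $t=0$ of
$$
f(g)=G_g(e^t)V(t,gt).
$$
Then, for some $\mu$ in the finite set,
\begin{itemize}
\item[(i)] $k(g)\le\mu g+C$ for all $g\ge g_1$;
\item[(ii)] if $\mu>0$, then $k(g)\ge\mu g-O_V(1)$ for infinitely many $g$;
\item[(iii)] if $\mu=0$ and $k(g)=0$ for $g_1\le g\le g_2$, then $k(g)=0$ for all $g\ge g_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the ring of rational functions of $g$ without poles at the integers $g\ge g_1$, where $g_1$ will be increased finitely many times, independently of $V$. We allow power series in a fixed root of $t$. We use the $t$-adic absolute value with $|t|=1/2$, and the maximum norm on vectors. Let $\sigma$ be the automorphism $g\mapsto g+1$ of $K=\C(g)((t))$. For $x\in\mathcal O((t))$ we have $|x(g)|\le|x|$ for all $g\ge g_1$, with equality for large $g$.

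The entries of $G_g(e^t)$ are annihilated by a computable operator $\mathcal L\in\C[g][[t]][\sigma]$ with nonzero constant term. We factor it by slopes (compare \cite[Chapter 14]{Ke}). Choose $\mu$ so that, up to a power of $t$, we have $\mathcal L=\sum c_i(t^\mu\sigma)^i$ with all $|c_i|\le1$, and with equality for $i=0$ and for some $i>0$. Let $j$ be the largest such $i$, and increase $g_1$ until $c_0$ and $c_j$ are units of $\mathcal O[[t]]$. Hensel's lemma, which here needs only right division by a monic operator, splits off a monic right factor of degree $j$.

Repeating this, we write $\mathcal L$ as a unit of $\mathcal O((t))$ times $\mathcal L_1\cdots\mathcal L_s$. Each $\mathcal L_i$ is a monic polynomial in some $t^\mu\sigma$ over $\mathcal O[[t]]$ with unit constant term, and the exponents $\mu$ decrease with $i$. For each entry $G$ of $G_g(e^t)$, take the sequences $(t^\mu\sigma)^j\mathcal L_{i+1}\cdots\mathcal L_sG$ with $0\le j<\deg\mathcal L_i$ as coordinates, where $\mu$ is the exponent of $\mathcal L_i$. We obtain $f(g)=v(g)y(g)$, where $v$ is a row of entries of $V(t,gt)$ and zeros, and
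\begin{equation}\label{tri}
y(g+1)=B(g)y(g),\qquad B=U\operatorname{diag}(t^{-\mu_i}).
\end{equation}
Here $U$ is invertible over $\mathcal O[[t]]$, and $U_{ij}=0$ if $\mu_i>\mu_j$.

Call $\mu_i$ the slope of the $i$-th coordinate. The slope of a nonzero vector $z$ is the largest slope of its nonzero coordinates, and $z^+$ denotes the part of $z$ with that slope. If $z$ solves \eqref{tri} and $z(g_1)$ has slope $\mu$, then
\begin{equation}\label{rate}
2^{\mu(g-g_1)}|z(g_1)^+|\le|z(g)|\le2^{\mu(g-g_1)}|z(g_1)| .
\end{equation}
The exterior powers of \eqref{tri} have the same form, and we denote their matrices by $B$ too.

Put $v_0=v$ and $v_{i+1}=\sigma(v_i)B$, so that $f(g+i)=v_i(g)y(g)$. Let $Z$ be the common kernel of the $v_i$ over $K$. If it has codimension $j$, then it is cut out by $v_0,\dots,v_{j-1}$. It therefore has a Pl\"ucker vector $\pi$ with entries in $\mathcal O((t))$. From $BZ=\sigma Z$ we get $B\pi=\lambda\,\sigma\pi$ with $\lambda\in K$. If $\pi$ has slope $\mu_\pi$, comparing the parts of that slope gives $|\lambda|=2^{\mu_\pi}$. It follows that $|\pi|=|\pi^+|$, since otherwise $|B\pi|<2^{\mu_\pi}|\pi|$.

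Replace $\pi$ by its multiple $B^{-1}\sigma(B)^{-1}\cdots\sigma^{L-1}(B)^{-1}\sigma^L\pi$ with $L$ large, and rescale by a power of $t$. Since the diagonal blocks of $U$ are invertible over $\mathcal O[[t]]$, we then have
$$
|\pi(g)|=|\pi^+(g)|=1\qquad\text{for \emph{every} }g\ge g_1 .
$$
So $\pi(g)$ is the Pl\"ucker vector of a subspace $Z(g)$, with $B(g)Z(g)=Z(g+1)$ and $v(g)Z(g)=0$.

Choose a set $I$ of coordinates, of total slope $\mu_\pi$, with $|\pi_I(g_1)|=1$. Subtract from $y$ the solution lying in the spaces $Z(g)$ that has the same $I$-coordinates at $g_1$, and call the result $y'$. Then $f=vy'$, and Cramer's rule gives $|y'(g_1)|\le|y(g_1)|$. If $y'=0$ there is nothing to prove. Otherwise let $\mu'$ be the slope of $y'(g_1)$, and put $\mu=\max(\mu',0)$. Then \eqref{rate} gives (i).

The $I$-coordinates of $y'(g_1)$ vanish, so $y'(g_1)\wedge\pi(g_1)$ has a nonzero coordinate of slope $\mu'+\mu_\pi$. By \eqref{rate} for the exterior powers, the distance from $y'(g)$ to $Z(g)$ is $\gg_V2^{\mu'g}$. For large $g$, the matrix with rows $v_0(g),\dots,v_{j-1}(g)$ has kernel $Z(g)$, bounded entries, and a maximal minor of fixed nonzero absolute value. Hence $\max_{0\le i<j}|f(g+i)|\gg_V2^{\mu'g}$, which gives (ii).

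Finally, let $\mu=0$. Then $y'$ is supported on the coordinates of slope at most $0$, where $B$ has entries in $\mathcal O[[t]]$, and $|y'(g)|\le|y(g_1)|$. So the polar coefficients of $y'(g)$ satisfy a fixed finite linear system over $\mathcal O$. Those of $f(g)$ are combinations of them with coefficients polynomial in $g$ of bounded degree. They therefore satisfy one computable recurrence with polynomial coefficients, independent of $V$. We get (iii) by taking $g_2$ to exceed $g_1$, and the integer zeros of the leading coefficient, by the order of this recurrence.
\end{proof}

We can now prove Theorem \ref{locglob}. Let $k(m,n)\ge0$ be the pole order of $F_n$ at the primitive $m$-th roots of unity. For $n\ge1$, the denominator of every term divides $(q;q)_{Cn}^C$ up to a power of $q$. Thus
\begin{equation}\label{trivial}
k(m,n)=O(n/m)\qquad(n\ge1).
\end{equation}

Write $\tau_0=M/m=h/m'$ in lowest terms, and choose $\gamma=\left(\begin{smallmatrix}m'&-h\\c&d\end{smallmatrix}\right)$ with $c\ge1$. Then $c\tau_0+d=1/m'$, and $t=-2\pi i\gamma\tau/M$ is a local coordinate at $\tau_0$ with $\tq=e^t$. For $N=gm'+j$ with $0\le j<m'$ we have
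$$
N\p-g\tp=j\p+\big(g(m'\omega-1),0\big),
$$
and $m'\omega-1$ vanishes at $t=0$. So Lemma \ref{rec} gives
$$
F_{n_0+2M(gm'+j)}(q)=G_g(e^t)V(t,gt),
$$
where $V$ depends on $m,n_0,j$, and $G_g$ belongs to a fixed finite list.

Apply Lemma \ref{local} to each pair $(n_0,j)$. Note that $g=\frac{\gcd(m,M)}{2M}\cdot\frac nm+O(1)$, and use \eqref{trivial} when $g<g_1$. We obtain a computable $A_0$, and numbers $\mu_m\ge0$ in a computable finite set, such that
\begin{equation}\label{linear}
k(m,n)\le\mu_m\frac nm+C\qquad\text{for all }m,n .
\end{equation}
If $\mu_m>0$, then $k(m,n)=\mu_mn/m+O_m(1)$ for infinitely many $n$. If $\mu_m=0$ and $k(m,n)=0$ for $n\le A_0m$, then $k(m,n)=0$ for all $n$.

Assume the hypothesis of the theorem with some $A\ge A_0$. Choose $m$ prime to $D$ with $\mu=\mu_m$ maximal. It suffices to show that $\mu>0$ implies $\mu\log A=O(1)$, for this is impossible once $A$ exceeds a computable bound. Let $n\to\infty$ through values with $k:=k(m,n)=\mu y+O_m(1)$, where $y=n/m$. For a primitive $m$-th root of unity $\zeta$, write
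$$
F_n(\zeta e^t)=\lambda(\zeta)t^{-k}+\cdots .
$$

We first bound $\lambda(\zeta)$ from above. Let $q=\zeta e^t$ with $|t|=\rho/(mn)$, where $\rho$ is a small constant. There is no other pole in this disc. In a factor $(q^a;q^d)_L$ of a term, group the binomials into blocks of length $m_1=m/\gcd(m,d)$. Replace the $j$-th block by
$$
\prod_{i=0}^{m_1-1}\big(1-\zeta^{a+di}e^{dm_1jt}\big)=1-\zeta^{am_1}e^{dm_1^2jt}.
$$
This changes the logarithm of its modulus by $O_m(1/j)$, and the incomplete block contributes $O_m(\log n)$. Since $\zeta^{am_1}$ is a $d$-th root of unity, the new block has modulus $\asymp1$ if $\zeta^{am_1}\ne1$, and $\asymp j/y$ otherwise. There are $O(y)$ blocks, so Stirling's formula gives $\log|(q^a;q^d)_L|=O(y)+O_m(\log n)$. The number of terms is polynomial in $n$. By Cauchy's inequality,
\begin{equation}\label{upper}
\log|\lambda(\zeta)|\le-\mu y\log(m^2y)+O(y)+O_m(\log n).
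\end{equation}

On the other hand, $F_n\prod_{j}\Phi_j^{k(j,n)}\in\Z[q,q^{-1}]$. Hence
$$
\lambda(\zeta)\,\Phi_m'(\zeta)^k\prod_{j\ne m}\Phi_j(\zeta)^{k(j,n)}
$$
is a nonzero algebraic integer. Let $\ell(j)$ be the average over $\zeta$ of $\log|\Phi_j(\zeta)|$, with $\Phi'_m$ in place of $\Phi_m$. Let $p$ denote a prime, $\phi$ Euler's function, and $i\ge1$. The classical formulas for cyclotomic resultants \cite{Ap} and discriminants give
$$
\ell(mp^i)=\log p,\qquad\ell(m/p^i)=\frac{\phi(m/p^i)}{\phi(m)}\log p,\qquad\ell(m)=\log m-\sum_{p\mid m}\frac{\log p}{p-1},
$$
and $\ell(j)=0$ in all other cases. In particular $\sum_{j\mid m}\frac mj\ell(j)=2\log m$. By \eqref{linear} and the maximality of $\mu$,
\begin{equation}\label{div}
\sum_{j\mid m}k(j,n)\ell(j)\le2\mu y\log m+O_m(1).
\end{equation}
For $p\nmid D$, our hypothesis gives $k(mp^i,n)=0$ unless $p^i<y/A$. For $p\mid D$ we use \eqref{trivial}. The estimates of Mertens and Chebyshev then yield
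\begin{equation}\label{mult}
\sum_{p,i}k(mp^i,n)\log p\le\sum_{p^i<y/A}\Big(\frac{\mu y}{p^i}+C\Big)\log p+O(y)=\mu y\log\frac yA+O(y).
\end{equation}
The norm of a nonzero algebraic integer has modulus at least $1$. Adding \eqref{upper}--\eqref{mult}, we find
$$
0\le-\mu y\log A+O(y)+O_m(\log n).
$$
Dividing by $y$ and letting $n\to\infty$ gives $\mu\log A=O(1)$, as required.
\qed

\section{Proof of Theorem \ref{main}}

The norm of a polynomial will mean the sum of the moduli of its coefficients. The \emph{size} of a vector of polynomials is the maximum of their degrees and of the logarithms of their norms.

In the next two lemmas, $d$ is fixed and $X$ exceeds a bound computable from the fixed data. We are given a set $\mathcal H$ of $\gg X/\log X$ primes $h\asymp X$, and for each $h\in\mathcal H$ a vector $P_h\in\Z[x]^d$ whose entries have norm $e^{O(X)}$. The first lemma turns an analytic relation on an arc into an algebraic relation on the whole circle.

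\begin{lemma}\label{peak}
Fix $0<\rho<1$, and let $|x_1|=1$ and $X\le\Lambda\le X^2$. Let $u$ be a holomorphic vector on $|x-x_1|\le\rho$ with $|u|\le e^\Lambda$ and $|u(x_1)|\ge e^{-\Lambda}$. Suppose that $u(\zeta)\cdot P_h(\zeta)=0$ for all $h\in\mathcal H$ and all primitive $h$-th roots of unity $\zeta$ in this disc. Then there is a nonzero $U\in\Z[x]^d$ of size at most $\Lambda\log^4X$ such that $\Phi_h$ divides $U\cdot P_h$ for all $h\in\mathcal H$.
\end{lemma}

\begin{proof}
Put $E=\lceil\Lambda\log X\rceil$ and $K=\lceil\Lambda\log^3X\rceil$. Let $u_K$ be the Taylor polynomial of $u$ at $x_1$ of degree less than $K$. Then $|u-u_K|\le2^{1-K}e^\Lambda$ for $|x-x_1|\le\rho/2$, and $|u_K|\le Ke^\Lambda(2/\rho)^K$ on the unit circle. Choose an integer $a$ such that $|(x+x_1)/2|^a\le\rho/4$ when $|x|=1$ and $|x-x_1|\ge\rho/2$. Set
$$
f_i=(x-x_1)^i\Big(\frac{x+x_1}2\Big)^{aK}u_K\qquad(0\le i<E).
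$$
On vectors of polynomials of degree less than $(a+2)K$, consider the Hermitian form
$$
\mathcal Q(U)=\sum_{h\in\mathcal H}\ \sum_{\Phi_h(\zeta)=0}|U(\zeta)\cdot P_h(\zeta)|^2+4^{-K}\|U\|_2^2 .
$$
Its matrix is real, its eigenvalues are at most $e^{O(\Lambda)}$, and $\mathcal Q(f_i)\le4^{-K}e^{O(E)}$.

Take a coordinate in which $|u(x_1)|\ge e^{-\Lambda}$. In this coordinate, the first $E$ Taylor coefficients of the $f_i$ at $x_1$ form a triangular matrix whose determinant has modulus at least $e^{-E\Lambda}$. Each of these Taylor coefficients is a linear functional of norm $K^{O(E)}$. So the Euclidean Gram determinant of the $f_i$ is at least $\exp(-O(\Lambda^2\log^3X))$. Complete the $f_i$ by an orthonormal basis of their orthogonal complement. Hadamard's inequality gives
$$
\det\mathcal Q\le4^{-KE}\exp\big(O(\Lambda^2\log^3X)\big)\le2^{-KE}.
$$
The dimension is $O(K)$, so Minkowski's theorem provides a nonzero integral $U$ with $\mathcal Q(U)<1$. Its size is $O(K)$. Each $U(\zeta)\cdot P_h(\zeta)$ is an algebraic integer all of whose conjugates have modulus less than $1$, so it is zero.
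\end{proof}

\begin{lemma}\label{extra}
Fix $x_0$ with $|x_0|=1$ and a bounded holomorphic vector $w$ on a small disc $|x-x_0|<4\rho$ not containing $1$. Let $\mathcal J$ be the arc $|x-x_0|\le\rho$ of the unit circle, and let $\mathcal J_0$ be one of its open halves. Suppose that, for each $h\in\mathcal H$, the function $w\cdot P_h$ vanishes at all $h$-th roots of unity in $\mathcal J_0$. Choose any $h$-th roots of unity $\zeta_h\in\mathcal J$. Then, with $\eta=4^{-d-1}$,
$$
|w(\zeta_h)\cdot P_h(\zeta_h)|\le\exp(-X^{1+\eta})
$$
for at least half of the primes $h\in\mathcal H$.
\end{lemma}

\begin{proof}
Put $L_s=X^{1+4^s\eta}$ for $0\le s\le d$, and let $\iota_h$ denote contraction with $P_h$. Starting from $\nu_0=1$, we construct nonzero elements $\nu_s\in\bigwedge^s\Z[x]^d$ of size at most $L_s$ whose coordinates have no common factor. They will satisfy $\Phi_h\mid\iota_h\nu_s$ for all $h\in\mathcal H$, after $O(X^{1/4})$ primes have been discarded.

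Given $\nu_s$, put $\Omega=w\wedge\nu_s$ and $\Lambda=X^{1+3\cdot4^s\eta}$. Then $|\Omega|\le e^{O(L_s)}$ on the disc. At the $h$-th roots of unity in the disc,
\begin{equation}\label{contract}
\iota_h\Omega=(w\cdot P_h)\nu_s .
\end{equation}

Suppose that some coordinate of $\Omega$ has modulus at least $e^{-\Lambda}$ at a point $x_1$ in the middle third of $\mathcal J_0$. Write its index set as $S\cup\{i\}$, where the $S$-coordinate of $\nu_s$ is nonzero. By \eqref{contract}, the vector $u=(\pm\Omega_{S\cup\{j\}})_{j\notin S}$, with suitable signs, annihilates $(P_{h,j})_{j\notin S}$ at the $h$-th roots of unity in $\mathcal J_0$. Lemma \ref{peak}, with radius $\rho/5$, gives a relation $U$ supported outside $S$. Then $U\wedge\nu_s\ne0$. Divide it by the greatest common divisor of its coordinates to obtain $\nu_{s+1}$, and discard those $h$ for which $\Phi_h$ divides this divisor. A factor in $\Z[x]$ of a polynomial of degree $L$ has norm at most $2^L$ times the norm of that polynomial. So $\nu_{s+1}$ has size at most $L_{s+1}$, and $O(L_{s+1}/X)$ primes are discarded.

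The process stops, because $\Omega=0$ when $s=d$. At that stage $|\Omega|\le e^{-\Lambda}$ on the middle third of $\mathcal J_0$. The two-constants theorem gives $|\Omega|\le e^{-\Lambda/C}$ on $\mathcal J$. In view of \eqref{contract}, it remains to show that
\begin{equation}\label{lower}
|\nu_s(\zeta_h)|\ge\exp\big(-O(L_s^2X^{-1}\log X)\big)
\end{equation}
for all but a quarter of the primes $h$.

This is clear if $\nu_s$ has a nonzero constant coordinate. Otherwise take a nonzero coordinate $\nu'$, and an integer combination $\nu''$ of the coordinates that is coprime to $\nu'$ and has size $O(L_s)$. Their Sylvester matrix has order $L=\deg\nu'+\deg\nu''$, and its determinant is a nonzero integer.

Suppose that $|\nu'|,|\nu''|\le e^{-T}$ at a quarter of the points $\zeta_h$, and select $k=\min(L,\lfloor\#\mathcal H/4\rfloor)$ of these points. In the Sylvester matrix, replace the coefficients of $1,x,\dots,x^{k-1}$ by the successive divided differences at the selected points. This change is unitriangular. The points are $\gg X^{-2}$ apart, so the new entries are at most $e^{-T}X^{O(k)}$. Hence
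$$
kT\le O(k^2\log X+LL_s).
$$
It follows that $T=O(L_s^2X^{-1}\log X)$, which proves \eqref{lower}.
\end{proof}

\begin{lemma}\label{diag}
Given a multisum $F_n(q)$ and $r\ge0$, one can compute $X_0$ with the following property. If $F_n$ has order at least $r$ at the primitive $n$-th roots of unity for $1\le n\le X_0$, then the same holds for all $n\ge1$.
\end{lemma}

\begin{proof}
Let $n=X$ be the least counterexample, and let $\nu<r$ be the order of $F_X$ there. By \eqref{trivial}, $\nu$ is bounded. We show that $X$ is bounded.

Use Lemma \ref{rec} with $\gamma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, $\tau_0=\sqrt2$ and $n_0\equiv X\pmod{2M}$, so that $\tq=e(1/(M\tau))$. The number $e(1/(M\sqrt2))$ is transcendental, by the Gelfond--Schneider theorem. Hence any given nonzero polynomial in $\tq$ with algebraic coefficients is bounded away from $0$ on a computable disc about $\tau_0$.

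Let $h\equiv1\pmod{M^2}$ be a large prime. Let $n=n_0+2MN\equiv X\pmod{M^2}$ be such that $\tau_*=Mh/n$ is close to $\sqrt2$. Put $\xi=e(X/M^2)$. At $\tau=\tau_*$ we have
$$
q=e(h/n),\qquad\tq=\xi\zeta,\qquad\zeta=e\Big(\frac{n-Xh}{M^2h}\Big).
$$
As $n$ varies, $\zeta$ runs through all the $h$-th roots of unity near $x_0=\xi^{-1}e(1/(M\sqrt2))$. They differ from $1$, so $h\nmid n$. Take $g=(h-1)/2$ and $\tau=\tau_*+\varepsilon$. Then
$$
N\tau-g=\frac12-\frac{n_0\tau}{2M}+\frac{h\varepsilon}{2\tau_*}.
$$
Thus each Taylor coefficient of $W(N\tau-g,\tau)$ in $\varepsilon$ is a polynomial in $h$ whose coefficients are fixed holomorphic functions of $\zeta$.

By definition, $G_g(x)$ has a denominator $\Delta_g(x)=c_0(x)\prod_{g_0\le i<g}c_1(x,x^i)$ with fixed polynomials $c_0,c_1$. Both $\Delta_g$ and the numerators are polynomials over $\Z[e(1/M)]$ of degree $O(h^2)$ and norm $e^{O(h)}$, where $e(1/M)$ is treated as a variable in taking norms.

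The points $(\xi\zeta)^i$, $i<g$, are $\gg1/h$ apart. The polynomial $c_1(\xi\zeta,\cdot)$ has bounded degree, and its leading coefficient is $\gg1$. So at $x=\xi\zeta$ all but $O(1)$ factors of $\Delta_g$ have modulus at least $h^{-O(1)}$. Each remaining factor has boundedly many monomials, and so vanishes to bounded order. Its first nonzero derivative is an algebraic integer of degree $O(h)$ whose conjugates are at most $h^{O(1)}$. Therefore $\Delta_g$ vanishes to bounded order at $\xi\zeta$, and its first nonzero derivative there has modulus at least $e^{-O(h\log h)}$. This order is the same for all primitive $h$-th roots $\zeta$, since they are conjugate over $\Q(e(1/M^2))$.

Extract the coefficient of $\varepsilon^\nu$ in \eqref{recip}, and clear denominators by a fixed power of that derivative. Absorb the constants and the powers of $e(1/M^2)$ into the holomorphic factors. We obtain
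\begin{equation}\label{coef}
[\varepsilon^\nu]\,F_n\big(e(h/n+\varepsilon/M)\big)=\lambda_{n,h}\;w(\zeta)\cdot P_h(\zeta),\qquad0<|\lambda_{n,h}|\le e^{O(h\log h)} .
\end{equation}
Here $w$ is one of finitely many holomorphic vectors near $x_0$, with computable length $d$ and a computable bound. The vector $P_h\in\Z[x]^d$ is independent of $n$, and its entries have norm $e^{O(h)}$.

Let $\mathcal J$ be a short arc centred at $x_0$, and let $\mathcal J_0$ be the half on which $\tau_*>\sqrt2$. Let $\mathcal H$ consist of the primes $h\equiv1\pmod{M^2}$ for which $Mh/X$ is near $\sqrt2$ and gives a point $\zeta_h$ in the other half. By the effective prime number theorem for a fixed progression, $\#\mathcal H\gg X/\log X$. For $h\in\mathcal H$, the $h$-th roots of unity in $\mathcal J_0$ correspond to integers $n<X$, for which \eqref{coef} vanishes. By Lemma \ref{extra}, the left-hand side of \eqref{coef} with $n=X$ has modulus at most $\exp(-\frac12X^{1+\eta})$ for $\gg X/\log X$ primes $h$. These primes are distinct modulo $X$, because $\mathcal J$ is short.

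However, $F_X$ is a quotient of two polynomials in $\Z[q]$ of degree $O(X^2)$ and norm $e^{O(X)}$. Both vanish to bounded order at the primitive $X$-th roots of unity. Up to the factor $(2\pi i/M)^\nu$, the numbers just estimated are therefore conjugates of a quotient of two nonzero integers of $\Q(e(1/X))$, all of whose conjugates are at most $e^{O(X)}$. Their product has modulus at least $e^{-O(X^2)}$. Hence $X^{2+\eta}/\log X=O(X^2)$, which bounds $X$.
\end{proof}

Now let $F_\n(q)$ be as in Theorem \ref{main}, and form the multisum
$$
F^*_n(q)=\sum_{|\n|\le n}F_\n(q)F_\n(q^{-1}).
$$
On the unit circle it equals $\sum|F_\n(q)|^2$. So it has a pole at a root of unity exactly when some $F_\n$ with $|\n|\le n$ does. Let $A$ be the integer given by Theorem \ref{locglob} for $F^*$. Put $E_m=F^*_{Am}$ if $\gcd(m,D)=1$, and $E_m=0$ otherwise. This is a multisum in $m$. Let $X_0$ be its bound from Lemma \ref{diag} with $r=0$, and set $n^*=AX_0$.

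Suppose that $F_\n\in R_D$ for $|\n|\le n^*$. Then $E_m$ is regular at the primitive $m$-th roots of unity for $m\le X_0$, and hence for all $m$. Thus $F^*_n$ is regular there whenever $\gcd(m,D)=1$ and $n\le Am$. By Theorem \ref{locglob}, every $F^*_n$ lies in $R_D$, and so does every $F_\n$. This proves Theorem \ref{main}.

Corollary \ref{cor} follows by applying the theorem to the multisum $F_\n/H_\n$. For the extra factor $\Phi_n(q)^r$, apply Lemma \ref{diag} to the same multisum, restricted to the integers $n$ prime to $D$.
\qed

\end{document}
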